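\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\X{\mathbb X}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\mes{\operatorname{mes}}
\def\eps{\varepsilon}
\def\La{\Lambda}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\bB{\mathbf B}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{On distinct distances on the sphere and in the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
We prove that $n$ points on the two--dimensional sphere, or in the hyperbolic plane, determine at least $cn$ distinct distances. This removes the logarithm from the Guth--Katz bound and gives the exact order of magnitude in the Erd\H{o}s distance problem for both geometries. More precisely, either one of the points already determines $cn$ distances, or the total number of distances is at least $n^{1+c}$.
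}

\section{Introduction}

The problem of distinct distances was posed by Erd\H{o}s in \cite{Erdos}. For a finite subset $P$ of a metric space, let $D(P)$ be the number of distinct non--zero distances in $P$. How small can $D(P)$ be if $|P|=n$? In the Euclidean plane the square grid has $D(P)\ll n/\sqrt{\log n}$, and Guth and Katz \cite{GK} proved that always
\begin{equation}\label{f:GK}
D(P)\gg \frac{n}{\log n}\,.
\end{equation}

The same question arises in the other two planes of constant curvature, the sphere $\mathbb S^2$ and the hyperbolic plane $\mathbb H^2$. Bound \eqref{f:GK} was extended to them by Tao \cite{Tao_blog} and by Rudnev and Selig \cite{RS} (for the sphere see also \cite{TYZ}). To our knowledge it has not been improved. In the other direction, a regular $n$--gon determines $\lfloor n/2\rfloor$ distances. No analogue of the grid was known, and it was open whether $o(n)$ distances are possible. We show that they are not.

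\begin{theorem}\label{t:main}
Let $P$ be a set of $n\ge2$ points in $\mathbb S^2$ or in $\mathbb H^2$. Then $D(P)\ge cn$, where $c>0$ is an absolute constant.
\end{theorem}

Thus the minimal number of distances has order exactly $n$ in both geometries, in contrast to the Euclidean plane. We deduce Theorem \ref{t:main} from the following dichotomy. Write $D_*(P)$ for the largest number of distinct distances from one point of $P$ to the other points.

\begin{theorem}\label{t:dich}
There is an absolute constant $c>0$ such that every set $P$ of $n\ge2$ points in $\mathbb S^2$ or in $\mathbb H^2$ satisfies $D_*(P)\ge cn$ or $D(P)\ge n^{1+c}$.
\end{theorem}

The proof does not use \eqref{f:GK}. We move a supposed counterexample into a number field and compare, by the product formula, the points of a circle with the whole set. This idea comes from the proof of the weak pinned distance theorem \cite{OAI}, which gives $D_*(P)\ge n^{1-o(1)}$ in the Euclidean plane. The new point is that in non--zero curvature the comparison leaves no slack at all (Proposition \ref{p:circles}). It follows that isosceles triangles with a given leg often have one of very few bases. These triangles produce about $n$ isometries, each of which maps a large part of $P$ into $P$, and growth in linear groups gives a contradiction.

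Section \ref{sec:def} contains the definitions and the known results that we need, and section \ref{sec:proof} contains the proof. In the last section we apply Theorem \ref{t:main} to closed surfaces.

\section{Definitions}\label{sec:def}

Logarithms are natural and $a_+=\max(a,0)$. We use the same letter for a set and its indicator function. The constants in $O(\cdot)$, $\ll$, $\gg$ are absolute unless a dependence is indicated.

\medskip
{\bf Geometry.} Put $x\cdot y=x_0y_0\pm(x_1y_1+x_2y_2)$. The space $\X$ is either $\mathbb S^2=\{x\cdot x=1\}$, with the plus sign, or $\mathbb H^2=\{x\cdot x=1,\ x_0>0\}$, with the minus sign. The number $t=x\cdot y$ is the cosine or the hyperbolic cosine of the distance. We call it the {\it length} of the pair $(x,y)$. A {\it motion} is an orientation--preserving isometry of $\X$.

The {\it ends} of $x$ are the stereographic images of $x$ and $-x$ in $\mathbb C\cup\{\infty\}$:
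$$
z_x=\frac{x_1+ix_2}{x_0+1}\,,\qquad w_x=\frac{x_1+ix_2}{x_0-1}\,.
$$
Motions act on ends by M\"obius maps. Let $\zeta_x$ be a M\"obius map sending $z_x$ to $0$ and $w_x$ to $\infty$. It is unique up to a factor, and rotations about $x$ multiply $\zeta_x$ by constants. Moving $x$ to $(1,0,0)$, we see that
\begin{equation}\label{f:lambda}
\frac{\zeta_x(z_y)}{\zeta_x(w_y)}=\lambda(t):=\frac{t-1}{t+1}\,,\qquad t=x\cdot y\,.
\end{equation}

\medskip
{\bf Heights.} Let $K\ni i$ be a number field. For a place $v$, let $|\cdot|_v$ extend the usual real or $p$--adic absolute value, and put $d_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For a real function $f$ on places put $\|f\|=\sum_v d_v|f_v|$. Let $\iota_v=1$ for archimedean $v$ and $\iota_v=0$ otherwise, so that $\|\iota\|=1$. For $a\ne0$ the product formula says that $\sum_v d_v\log|a|_v=0$, and the Weil height is
$$
h(a)=\sum_v d_v\log^+|a|_v=\tfrac12\big\|\log|a|\big\|\,.
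$$
A bounded number of arithmetic operations and square roots increases $1+h$ by a bounded factor. For $t\neq\pm1$ put $\La_v(t)=\big|\log|\lambda(t)|_v\big|$. Then $\|\La(t)\|=2h(t)+O(1)$.

\medskip
{\bf Walls.} A {\it wall} at $v$ is a disc $\{p\in K_v:|p-a|_v\le r\}$, taken together with its radius. Its two {\it sides} are this disc and its complement in $\mathbb P^1(K_v)$. We give the walls the measure
$$
\mes_v=\frac{da}{\mathrm{vol}\{|p|_v\le r\}}\,\frac{dr}{r}\,,
$$
where $da$ and $\mathrm{vol}$ denote the same Haar measure. This measure is invariant under M\"obius maps. Indeed, for finite $v$ it is the length measure on the Bruhat--Tits tree, and for complex $v$ it is the invariant measure on planes in hyperbolic $3$--space (see, e.g., \cite{Robertson}). On the union of the walls at all places we use $\mes=\sum_v d_v\mes_v$. Integrals with respect to $\mes_v$ and $\mes$ are written $\int_v$ and $\int$.

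Let $S_v(a,b\,|\,c,d)$ be the measure of the walls at $v$ which separate $\{a,b\}$ from $\{c,d\}$. Let $W_x$ be the set of all walls which separate $z_x$ from $w_x$. In the coordinate $\zeta_x$ a wall $B\in W_x$ is a disc containing $0$, and we denote its radius by $r_x(B)$.

\begin{lemma}\label{l:walls}
Let $a,b,c,d\in\mathbb P^1(K)$ be distinct, and let $B$ denote either side of a wall. Then
\begin{equation}\label{f:cross}
\int_v (B(a)-B(b))(B(c)-B(d))=\log\left|\frac{(a-d)(b-c)}{(a-c)(b-d)}\right|_v\,,
\end{equation}
\begin{equation}\label{f:S}
S_v(a,b\,|\,c,d)=\log^+\left|\frac{(a-c)(b-d)}{(a-b)(c-d)}\right|_v+O(\iota_v)\,.
\end{equation}
Further, $\log r_x$ maps the measure $\mes_v$ on $W_x$ to Lebesgue measure. For a fixed $p$, outside a subset of $W_x$ of measure $O(\iota_v)$,
\begin{equation}\label{f:radial}
p\ \text{lies on the side of}\ z_x\quad\Longleftrightarrow\quad|\zeta_x(p)|_v\le r_x(B)\,.
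\end{equation}
\end{lemma}
\begin{proof}
The discs of radius less than $R$ which contain $a$ and $c$ have measure $\log(R/|a-c|_v)+\mathrm{const}+o(1)$ as $R\to\infty$. This gives \eqref{f:cross}. The statement on $\log r_x$ follows from the definition of the measure. For finite $v$ equivalence \eqref{f:radial} is exact. For complex $v$, a random disc of radius $r$ containing $0$ misses a point $q$ if $r<|q|/2$, and it contains $q$ with probability $1-O(|q|/r)$. Integration over $r$ gives \eqref{f:radial}. Finally, to obtain \eqref{f:S} take $b=0$, $c=1$, $d=\infty$ and apply the same computation to $q=a$ and $q=1$.
\end{proof}

By \eqref{f:lambda} and \eqref{f:radial}, a pair $(x,y)$ of length $t\ne\pm1$ satisfies
\begin{equation}\label{f:overlap}
\mes_v(W_x\cap W_y)=\La_v(t)+O(\iota_v)\,.
\end{equation}

\medskip
{\bf Known results.} We use three facts.

(A) For any set $A$ of $n$ complex numbers and $3\le k\le n$, there are $O(n^6/k^5)$ M\"obius maps $g$ with $|A\cap gA|\ge k$, see Solymosi and Tardos \cite{ST}.

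(B) Let $G\subset\mathrm{GL}_3(\mathbb C)$ be finite, $M\ge2$, and suppose that $g_1g_2^{-1}=g_3g_4^{-1}$ has at least $|G|^3/M$ solutions in $G$. Then some coset of a nilpotent subgroup contains $\gg M^{-O(1)}|G|$ elements of $G$. This is the non--commutative Balog--Szemer\'edi--Gowers theorem \cite{Tao} combined with the theorem of Breuillard, Green and Tao \cite{BGT} on approximate subgroups of $\mathrm{GL}_d(\mathbb C)$.

(C) There are $O(N^{4/3})$ incidences between $N$ points of $\mathbb R^2$ and $N$ translates of the graph of a strictly convex function, see \cite{PS}.

\section{Proof of the main result}\label{sec:proof}

Suppose that Theorem \ref{t:dich} is false. Then there is a sequence of sets $P\subset\X$ with
\begin{equation}\label{f:assume}
n=|P|\to\infty\,,\qquad D_*(P)=o(n)\,,\qquad D(P)\le n^{1+o(1)}\,.
\end{equation}
All limits below refer to this sequence, and we pass to subsequences freely. ``With high probability'' means with probability $1-o(1)$.

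Deleting at most half of the points, we may assume that no two points are antipodal. Then all $2n$ ends are distinct. These conditions and the equalities between lengths form a finite system of polynomial equations and inequalities over $\mathbb Q$. By Tarski's principle we may therefore assume that all coordinates are real algebraic numbers. Let $K$ be generated by them and by $i$. No estimate below depends on $K$. Put
$$
H=1+\max_{x,y\in P}h(x\cdot y)\,.
$$
First we show that $H$ is the only scale of heights in $P$.

\begin{lemma}\label{l:heights}
The cross--ratio of any four distinct ends has height $O(H)$. All but $o(n^2)$ pairs of points of $P$ satisfy $1+h(x\cdot y)\gg H$.
\end{lemma}
\begin{proof}
Move two points $a,b\in P$ so that $a=(1,0,0)$ and $b_2=0$. The coordinates of any $y\in P$ are then obtained from $a\cdot b$, $a\cdot y$, $b\cdot y$ by a bounded number of arithmetic operations and square roots. This gives the first statement.

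A non--zero quadratic form vanishes at no more than $4D_*(P)+1=o(n)$ points of $P$. Indeed, its zeros in $\X$ lie on a curve of degree at most four. This curve contains at most two circles and meets every other circle in at most four points, so it is enough to count from a point of $P$ which is not a centre of these two circles. In particular, almost all triples of points of $P$ are linearly independent.

Suppose that a fixed positive proportion of pairs satisfy $1+h(x\cdot y)\le H'$. By convexity, there are linearly independent $a_1,a_2,a_3\in P$ and a set $S\subseteq P$ of fixed positive density such that the vectors $T_y=(a_i\cdot y)_{i\le3}$, $y\in S$, have entries of height at most $H'$. The Gram matrix $\Gamma$ of the $a_i$ satisfies the linear equations $T_y^{\top}\Gamma^{-1}T_y=1$, $y\in S$. By the previous paragraph they determine $\Gamma^{-1}$, and hence so do six of them. Thus the entries of $\Gamma$, and the coordinates of the points of $S$ in the basis $a_1,a_2,a_3$, have height $O(H')$. Every $x\in P$ is the centre of a circle through three points of $S$, because $|S|>2D_*(P)+1$. So the coordinates of $x$ have height $O(H')$ too. It follows that $H=O(H')$, with an absolute constant.
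\end{proof}

We delete two points from $P$ and keep three of their ends as {\it reference points}. We continue to write $n=|P|$, and we do not change $H$.

Let $Q\subseteq P$ and $N=|Q|\ge2$. Let $\mu$ be the uniform probability measure on the $2N$ ends of $Q$. When $Q$ is given, we identify each wall with a side $B$ such that $\mu(B)\le1/2$. Let $m_x(B)=B(z_x)+B(w_x)$, and let $\chi(B)\le2\mu(B)$ be the proportion of $x\in Q$ with $B\in W_x$.

For distinct ends $p,q$ put $k(p,q)=\int B(p)B(q)$. A random pair of distinct ends lies outside $B$ with probability at least $1/6$. Hence $k(p,q)=O(H)$ by \eqref{f:S} and Lemma \ref{l:heights}. By \eqref{f:cross} and the product formula, $k(a,c)+k(b,d)=k(a,d)+k(b,c)$ for any four distinct ends. So the number $\alpha(p)=\frac12(k(p,q)+k(p,r)-k(q,r))$ does not depend on $q,r$, and
\begin{equation}\label{f:add}
k(p,q)=\alpha(p)+\alpha(q)\,,\qquad \alpha=O(H)\,.
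\end{equation}
Let $(x,y)$ be a uniformly random pair of distinct points of $Q$. Then $\E(m_y\mid x)\le4\mu$, and the bound $k=O(H)$ gives
\begin{equation}\label{f:basic}
\int_{\mu\ge1/N}\mu^2=O(H)\,,\qquad
\E\int_{\mu\le\eta}m_xm_y\,1_{\{m_x=2\ \mathrm{or}\ m_y=2\}}=O(\eta H)
\end{equation}
for any $\eta>0$. Finally, put
$$
\beta_v(x,y)=\tfrac12\log|\zeta_x(z_y)\zeta_x(w_y)|_v-\rho_v(x)\,,
$$
where $\rho_v(x)$ is chosen so that the mean of $\beta_v(x,y)$ over $y\in Q\setminus\{x\}$ is zero. This function does not depend on the normalization of $\zeta_x$. We write $\E_Y$ for the mean over $y\in Y$.

The next proposition is the main step. The count in Step 2 is related to the argument of Cilleruelo and C\'ordoba \cite{CC} on lattice points on short arcs.

\begin{proposition}\label{p:circles}
Let $Q\subseteq P$. Suppose that for every $x\in Q$ the set $Q\setminus\{x\}$ is split into classes, each lying on a circle with centre $x$. Let $(x,y)$ be a uniformly random pair of distinct points of $Q$, let $Y$ be the class of $y$, and assume that $\E|Y|^{-1}\to0$. Then $H\to\infty$, and
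\begin{equation}\label{f:A1}
\int_{\mu>\eta}\chi=o(H)\qquad\text{for every fixed }\eta>0\,,
\end{equation}
\begin{equation}\label{f:A2}
\E\,\|\E_Y\beta\|=o(H)\,,
\end{equation}
\begin{equation}\label{f:A3}
\E\,\big\|\big(|\beta(x,y)|-\tfrac12\La(x\cdot y)\big)_+\big\|=o(H)\,.
\end{equation}
\end{proposition}
\begin{proof}
It is enough to prove the conclusions along a subsequence of any given subsequence. Put $\eps=\E|Y|^{-1}\ge1/N$. We may assume that $H^{-1}\int_{\mu>1/l}\mu^2$ converges for every integer $l\ge1$. The limits increase with $l$ and are bounded, by \eqref{f:basic}. So if $\sigma\to0$ sufficiently slowly, then $\eps=o(\sigma^2)$ and
\begin{equation}\label{f:UI}
\lim_{\eta\to0}\ \limsup_{n\to\infty}\ H^{-1}\int_{\sigma<\mu\le\eta}\mu^2=0\,.
\end{equation}
Call a side {\it light} if its mass is at most $\sigma$. Let $\cL$ be the set of walls with a light side, and let $\cH$ be the set of the remaining, {\it heavy}, walls. Then $\mes\cH=O(H/\sigma^2)$.

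\smallskip
{\it Step 1.} Let $p_z(B)$ and $p_w(B)$ be the proportions of $y\in Y$ with $z_y\in B$ and with $w_y\in B$, respectively. Choose $y'$ uniformly in $Y$ and put
$$
I(B)=1_{\{y\ne y'\}}\big(B(z_y)B(z_{y'})+B(w_y)B(w_{y'})\big)\,.
$$
Each of $x,y,y'$ is uniform in $Q$. If $\bar\alpha$ is the mean of $\alpha$, then \eqref{f:add} gives
$$
\E\int I=4\bar\alpha+O(\eps H)\,,\qquad \E\int m_xm_y=8\bar\alpha\,.
$$
For each wall, $\E I=\E(p_z^2+p_w^2)+O(\eps)$, $\E\, m_xm_y=4\mu^2+O(1/N)$ and $\E(p_z+p_w)=2\mu$. Using these formulas on $\cH$, we obtain
\begin{equation}\label{f:V}
V:=\E\int_{\cH}\big((p_z-\mu)^2+(p_w-\mu)^2\big)=\frac12\,\E\int_{\cL}m_xm_y-\E\int_{\cL}I+o(H)\,.
\end{equation}

\smallskip
{\it Step 2.} By \eqref{f:lambda}, one M\"obius map $M$ fixes both ends of $x$ and sends $z_y$ to $w_y$ for all $y\in Y$. For a side $B$ let $B^*$ be the complement of $MB$. Then for every $y\in Y$ exactly one of the inclusions $z_y\in B$, $w_y\in B^*$ holds. Let $\cA$ be the set of light sides $B$ of walls from $W_x$ such that $B^*$ is light too. It depends only on $x$ and $Y$. Since $B\mapsto B^*$ preserves the measure,
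$$
R_v:=\int_{v,\,\cL}m_xm_y-\mes_v\cA\ge0\,.
$$
In particular, $\mes\cA=O(H)$. Keeping in $I$ only the first term for $B\in\cA$ and only the second term for the corresponding $B^*$, we get
$$
\E\int_{\cL}I\ge\E\int_{\cA}\Big(p_z^2+(1-p_z)^2-\frac1{|Y|}\Big)
=\frac12\,\E\mes\cA+2\,\E\int_{\cA}\Big(p_z-\frac12\Big)^2-o(H)\,.
$$
Together with \eqref{f:V} this gives
\begin{equation}\label{f:V2}
V+2\,\E\int_{\cA}\Big(p_z-\frac12\Big)^2\le\frac12\,\E\|R\|+o(H)\,.
\end{equation}

\smallskip
{\it Step 3.} Let us show that $\E\|R\|=o(H)$. Given $x$ and $v$, let $U_0$ and $U_\infty$ be the largest sets of the form $\{|\zeta_x|_v<r_0\}$ and $\{|\zeta_x|_v>r_\infty\}$ of mass at most $\sigma$. Let $\cE_v$ be the event that $y$ has an end in $U_0\cup U_\infty$. Then $\Pr(\cE_v\mid x)\le8\sigma$.

Call a light side of a wall from $W_x$ {\it stray} if it lies neither in $U_0$ nor in $U_\infty$. There are no stray sides at finite places. At a complex place, a stray disc containing $0$, with centre $a$ and radius $r$, satisfies $r\ge r_0/2$ and $r-|a|<r_0$. Such discs have measure $O(1)$, and the same holds for the sides containing $\infty$. So stray sides contribute $O(\sigma)$ to $\E\int m_xm_y$. By \eqref{f:basic}, light sides with $m_x=2$ contribute $O(\sigma H)$.

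It remains to count the light sides $B\notin\cA$ which are not stray and contain $z_y$ and exactly one end of $x$. The corresponding term with $w_y$ is treated in the same way, using $M^{-1}$. Such a side exists at $v$ only if $\cE_v$ occurs. As $B^*$ is not light, either the wall $MB$ is heavy or the side $MB$ is light. The first case contributes at most
$$
\E\sum_v d_v1_{\cE_v}\mes_v(W_x\cap\cH)\le16\int_{\cH}\sigma\mu\,.
$$
This is $o(H)$ by \eqref{f:basic} and \eqref{f:UI}, since $\sigma\mu\le\mu^2$ on $\cH$. In the second case the light sides $B\ni z_y$ and $MB\ni w_y$ contain the same end of $x$, say $z_x$. Consider the one of them which corresponds to the end of $y$ with the larger value of $|\zeta_x|_v$. By \eqref{f:radial}, outside a set of measure $O(\iota_v)$ it contains both ends of $y$. The exceptional set contributes $O(\sigma)$, because $\cE_v$ must occur, and the rest contributes $O(\sigma H)$ by \eqref{f:basic}.

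Thus $\E\|R\|=o(H)$, and both terms on the left of \eqref{f:V2} are $o(H)$. Put
$$
T_v=\int_{v,\,W_x\cap\cH}\big(|p_z-\mu|+|p_w-\mu|\big)\,.
$$
The expected contribution of a wall to this integral is $O(\mu^2)$. For fixed $\eta$, the walls with $\mu>\eta$ contribute $O(\eta^{-1}\sqrt{HV})=o(H)$ to $\E\|T\|$, by the Cauchy--Schwarz inequality. Hence \eqref{f:UI} gives $\E\|T\|=o(H)$.

\smallskip
{\it Step 4.} Now we prove that $H\to\infty$. For $B\in W_x$ put $e(B)=B(z_x)-B(w_x)=\pm1$. Averaging \eqref{f:cross} over $Y$, we have
$$
\La_v=\Big|\int_{v,\,W_x}e\,(p_z-p_w)\Big|\le T_v+\mes_v\cA+\E_YR_v\,.
$$
If $\cE_v$ fails, then $\mes_v\cA$ is at most the integral of $m_y$ over the stray sides at $v$. Therefore
\begin{equation}\label{f:arch}
\E\sum_{v\mid\infty}d_v\min(1,\La_v)=o(H)\,.
\end{equation}
Suppose that $H$ is bounded along a subsequence, and take any seven points of $Q$. The matrix of their lengths has rank at most three and ones on the diagonal. At each complex place its real part has rank at most six and so is singular. Hence some off--diagonal entry $t$ has $|\mathrm{Re}\,t|\ge1/6$ at this place. Since $|t+1|^2-|t-1|^2=4\,\mathrm{Re}\,t$, this entry has $\La_v(t)\gg(1+|t|_v)^{-2}$. On a set of complex places of total weight at least $1/2$, all $21$ lengths satisfy $|t|_v\le e^{42H}$. Averaging over the seven points, we see that the left--hand side of \eqref{f:arch} is bounded away from zero, a contradiction.

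\smallskip
{\it Step 5.} Errors $O(1)$ are now $o(H)$. By \eqref{f:radial}, the function $e(B)(B(z_y)-B(w_y))$ has a constant sign on the walls of $W_x\cap W_y$ at $v$, outside a set of measure $O(\iota_v)$. This sign depends only on $x\cdot y$. So $\E_Y\mes_v(W_x\cap W_y\cap\cH)\le T_v+O(\iota_v)$, whence $\int_{\cH}\chi^2=o(H)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{f:chimu}
\int_{\cH}\chi\mu=o(H)\,,
\end{equation}
and \eqref{f:A1} follows. Next, put
$$
\beta'_v(x,y)=-\frac12\int_{v,\,W_x}e\,(m_y-2\mu1_{\cH})\,.
$$
By \eqref{f:cross}, $\beta$ is obtained from $\beta'$ by subtracting its mean over $y$. Since $e(B^*)=-e(B)$,
$$
2|\E_Y\beta'_v|\le T_v+\int_{v,\,\cA}|2p_z-1|+\E_YR_v\,.
$$
Hence $\E\|\E_Y\beta'\|=o(H)$. Consequently $\E\|\beta-\beta'\|=o(H)$, and \eqref{f:A2} follows. Finally,
$$
2|\beta'_v|\le\mes_v(W_x\cap W_y)+2\mes_v\{B\in W_x\cap\cL:m_y=2\}+\int_{v,\,W_x\cap\cH}(m_y+2\mu)\,.
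$$
Applying \eqref{f:overlap}, \eqref{f:basic} and \eqref{f:chimu} to the three terms, we obtain \eqref{f:A3}.
\end{proof}

By \eqref{f:assume}, Proposition \ref{p:circles} applies to $Q=P$ and the full distance classes $Y(x,t)=\{y\in P:x\cdot y=t\}$. From now on $\beta$ and $\rho$ refer to $Q=P$. Since $H\to\infty$, Lemma \ref{l:heights} gives an absolute constant $c_0>0$ such that almost all pairs have $h(x\cdot y)\ge c_0H$. We call the lengths $t$ with $h(t)\ge c_0H$ {\it typical}.

For a wall $B\in W_x$ at $v$ put $s(B)=\log r_x(B)-\rho_v(x)$. By \eqref{f:radial}, up to measure $O(\iota_v)$ at each place,
\begin{equation}\label{f:interval}
W_x\cap W_y=\{B\in W_x:|s(B)-\beta_v(x,y)|\le\La_v(t)/2\}\,,\qquad t=x\cdot y\,.
\end{equation}
The set $\cF_0(x,t)=\{B\in W_x:|s(B)|\le\La_v(t)\}$ has measure $O(H)$, and \eqref{f:A3} gives
\begin{equation}\label{f:F0}
\E\mes\big((W_x\cap W_y)\setminus\cF_0(x,t)\big)=o(H)\,.
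\end{equation}

Now we pass to higher moments. Put $\ell(x,y)=\mes(W_x\cap W_y)$ and $Z_j=\E\,\ell^j$, so that $H^j\ll_jZ_j\ll_jH^j$. Let $\Pr_j$ be the uniform probability measure on the tuples
$$
(x,y,\bB)\,,\qquad x\neq y\,,\qquad \bB=(B_1,\dots,B_j)\in(W_x\cap W_y)^j\,.
$$
Its density is $1/(n(n-1)Z_j)$. The law of $(x,y)$ under $\Pr_j$ has density $O_j(1)$ with respect to the uniform law, so \eqref{f:A3} and \eqref{f:F0} remain true under $\Pr_j$. Put
$$
Q=Q(\bB)=\{u\in P:B_1,\dots,B_j\in W_u\}\,.
$$
Given $Q$, the pair $(x,y)$ is a uniformly random pair of distinct points of $Q$. This is a form of dependent random choice \cite{FS}. As in arguments with higher energies (see, e.g., \cite{Shkredov}), we increase $j$ until one more step changes little.

\begin{lemma}\label{l:stable}
Let $\gamma,\delta,C>0$ be fixed. Then there is $j$ such that the following holds along a subsequence. Let $\xi$ be a random variable with finitely many values, jointly distributed with $(x,y,\bB)\sim\Pr_j$, and suppose that $\Pr(y\mid Q,x,\xi)\le n^{-\gamma}$ with high probability. Then any family of sets $\cF=\cF(x,\xi)\subseteq W_x$ of measure at most $CH$ satisfies
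$$
\E\mes(\cF\cap W_y)\le(\delta+o(1))H\,.
$$
\end{lemma}
\begin{proof}
Write $\E_j$ for the expectation under $\Pr_j$, and let $\mu$ and $\chi$ refer to the random set $Q$. Let $f_j(x,y)\in[0,\log n]$ be the conditional mean of $\log|Q|$ under $\Pr_j$. The ratios $r_j=Z_{j+1}/Z_j$ increase and lie between two absolute multiples of $H$. So $\sum_j(r_{j+1}/r_j-1)=O(1)$. The $L^1$ distance between the laws of $(x,y)$ under $\Pr_j$ and $\Pr_{j+1}$ is
$$
\E_j|\ell/r_j-1|\le(r_{j+1}/r_j-1)^{1/2}\,.
$$
Telescoping, we get $\sum_{j<J}\E_j(f_j-f_{j+1})\ll\sqrt J\log n$. But $f_j-f_{j+1}$ is the conditional mean of $\log(1/\chi(B))$ for one more random wall $B\in W_x\cap W_y$. Fix a small $\eps>0$ and take $J$ large in terms of $\eps$ and $\gamma$. By Markov's inequality there is $j<J$, constant along a subsequence, such that
\begin{equation}\label{f:stable}
\E_j\mes\{B\in W_x\cap W_y:\mu(B)\le n^{-\gamma/3}\}\le\eps H\,.
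\end{equation}

Let $Y=Y(x,t)$. Summing first over $y\in Y$, we see that for any $\theta>0$
$$
\Pr_j\big(\bB\in\cF_0(x,t)^j,\ |Y\cap Q|\le\theta|Y|\big)\le\theta\,O(H)^j/Z_j\ll_j\theta\,.
$$
By \eqref{f:F0}, $\bB\in\cF_0(x,t)^j$ with high probability. Also $|Y|\to\infty$ in probability. Hence $\E_j|Y\cap Q|^{-1}\to0$. So Proposition \ref{p:circles} applies to $Q$ and the classes $Y\cap Q$, uniformly outside an event of probability $o(1)$. By \eqref{f:A1}, $\E\int_{\cF}\mu\le\eta CH+o(H)$ for every fixed $\eta>0$, that is,
\begin{equation}\label{f:Fmu}
\E\int_{\cF}\mu=o(H)\,.
\end{equation}

Given $(Q,x,\xi)$, define a measure $\nu$ on the ends of $Q$. Each end of $y$ gets the mass $\frac12\Pr(y\mid Q,x,\xi)$ if this conditional probability is at most $n^{-\gamma}$, and gets no mass otherwise. Then $\E(\nu\mid Q)\le\mu$, and the expected total mass of $\nu$ is $1-o(1)$. In particular, $|Q|\ge n^\gamma/2$ with high probability, and we discard the other sets $Q$. The function $f=\nu-\mu$ satisfies $\sum_pf(p)^2=O(n^{-\gamma})$. By \eqref{f:add},
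$$
\E\int\sum_{p\ne q\in B}f(p)f(q)=2\,\E\Big(\sum_pf(p)\sum_q\alpha(q)f(q)-\sum_p\alpha(p)f(p)^2\Big)=o(H)\,.
$$
The walls with $\mu>n^{-\gamma/3}$ have measure $O(Hn^{2\gamma/3})$, and on them the integrand is $f(B)^2+O(n^{-\gamma})$. On the other walls it is at least $-2\sum_{p\ne q\in B}\nu(p)\mu(q)$, so its expectation given $Q$ is at least
$$
-2\sum_{p\ne q\in B}\mu(p)\mu(q)\ge-\tfrac12\,\E(m_xm_y\mid Q)-|Q|^{-1}\,\Pr(m_x=2\mid Q)\,.
$$
Using \eqref{f:basic}, \eqref{f:stable} and $k(z_x,w_x)=O(H)$, we obtain
$$
\E\int_{\mu>n^{-\gamma/3}}f(B)^2\le(\eps+o(1))H\,.
$$
If $B\in W_y$, then $B$ contains an end of $y$. So by \eqref{f:stable}, \eqref{f:Fmu} and the Cauchy--Schwarz inequality,
$$
\E\mes(\cF\cap W_y)\le\eps H+2\,\E\int_{\cF,\ \mu>n^{-\gamma/3}}(|f|+\mu)+o(H)\le(\eps+2\sqrt{C\eps}+o(1))H\,.
$$
It remains to take $\eps$ small.
\end{proof}

Before applying Lemma \ref{l:stable} we choose orientations of pairs. The quantity $b_v(t)=S_v(z_x,w_x\,|\,z_y,w_y)$ depends only on $t=x\cdot y$. By \eqref{f:S} it equals $\log^+|(t-1)/2|_v+O(\iota_v)$, so $\|b(t)\|=h(t)+O(1)$. For two reference points $q,q'$, let $\pi_v(x,y)\le b_v(t)$ be the measure of the walls at $v$ which separate $\{z_x,w_x\}$ from $\{z_y,w_y,q,q'\}$. Call an ordered pair $(x,y)$ {\it good} if $t$ is typical and $\|\pi(x,y)\|\ge\|b(t)\|/6$ for some choice of $q,q'$. Every wall has two of the three reference points on one side. So if $t$ is typical, then at least one of $(x,y)$, $(y,x)$ is good. Let $Y^+(x,t)$ be the set of $y\in Y(x,t)$ such that $(x,y)$ is good.

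Given a typical $t$, choose uniformly a good pair $(\tilde x,\tilde y)$ of length $t$, and then choose uniformly $\tilde y'\in Y^+(\tilde x,t)$. Let $\kappa(t,t')$ be the probability that the base $\tilde y\cdot\tilde y'$ of this isosceles triangle equals $t'$. For $\gamma>0$ put
$$
L_t=\{t':\kappa(t,t')\ge n^{-\gamma}\}\,,\qquad\text{so that}\quad|L_t|\le n^\gamma\,.
$$

\begin{lemma}\label{l:bases}
Let $\gamma>0$ be fixed and let $t$ be the length of a uniformly random pair. Then the probability that $t$ is typical and $\tilde y\cdot\tilde y'\in L_t$ does not tend to zero.
\end{lemma}
\begin{proof}
Suppose that it tends to zero. At each place $v$ we colour the pairs of length $t$ in five colours, according to the value of $\beta_v$. Four {\it proper} colours correspond to the quarters of the segment $[-\La_v(t),\La_v(t)]$, and the fifth to its complement. Suppose that distinct pairs $(\tilde x,\tilde y)$, $(\tilde x,\tilde y')$ of length $t$ have the same proper colour at $v$, and let $t'=\tilde y\cdot\tilde y'$. Then \eqref{f:overlap} and \eqref{f:interval} give $\La_v(t')\ge\La_v(t)/2-O(\iota_v)$. So, for a suitable absolute constant $C_0$ and any $x$, the set
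$$
\cF(x,t')=\{B\in W_x:|s(B)|\le2\La_v(t')+C_0\iota_v\}
$$
contains all walls of $\cF_0(x,t)$ at this place. We put $\cF(x,1)=\emptyset$. We have $\mes\cF(x,t')\le CH$ with an absolute $C$. Take $j$ from Lemma \ref{l:stable} with the parameters $\gamma/2$, $c_0/10$, $C$.

Sample $(x,y,\bB)$ from $\Pr_j$. Let $t=x\cdot y$, and let $v_1,\dots,v_j$ be the places of $B_1,\dots,B_j$. If $t$ is not typical, put $t'=1$. Otherwise choose independently and uniformly a good pair $(\tilde x,\tilde y)$ of length $t$. Let $Z$ be the set of points of $Y^+=Y^+(\tilde x,t)$ which have the same colours as $\tilde y$ at $v_1,\dots,v_j$. Choose $\tilde y'\in Z$ uniformly and put $t'=\tilde y\cdot\tilde y'$.

For any $\theta>0$ the probability that $|Z|\le\theta|Y^+|$ is at most $5^j\theta$. Outside this event, choosing $\tilde y'$ in $Z$ rather than in $Y^+$ multiplies probabilities by at most $1/\theta$. Also $|Y^+|\to\infty$ in probability, by \eqref{f:assume}. Hence, with high probability,
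\begin{equation}\label{f:nice1}
t\ \text{is typical}\,,\qquad t'\ne1\,,\qquad \kappa(t,t')<n^{-\gamma}\,,\qquad |Z|\ge n^{-\gamma/4}|Y^+|\,.
\end{equation}
By \eqref{f:A3}, the sum of $d_v\La_v(t)$ over the places where $(\tilde x,\tilde y)$ has the fifth colour has expectation $o(H)$. Given $(x,y)$, each $v_i$ equals $v$ with probability $d_v(\La_v(t)+O(\iota_v))/\ell$. So the colours at $v_1,\dots,v_j$ are proper with high probability. By \eqref{f:F0} we then have, with high probability,
\begin{equation}\label{f:nice2}
\bB\in\cF(x,t')^j\,.
\end{equation}
Given $Z$, the points $\tilde y,\tilde y'$ are independent and uniform in $Z$. So at any place they have the same colour with probability at least $1/5$. Using \eqref{f:overlap} and \eqref{f:F0} again, we get
\begin{equation}\label{f:large}
\E\mes(\cF(x,t')\cap W_y)\ge\tfrac15\,\E\|\La(t)\|-o(H)\ge(c_0/5-o(1))H\,.
\end{equation}

On the other hand, for each $(x,t',\bB)$ there are at most $n^{\gamma/2}$ points $y$ with $\Pr(y\mid Q,x,t')>n^{-\gamma/2}$. Given $(x,y,\bB)$, the probability that a particular $t'$ is chosen and \eqref{f:nice1} holds is at most $n^{\gamma/4}\cdot n^{-\gamma}$. We sum over $x$, over $t'$, over $\bB\in\cF(x,t')^j$ and over these points $y$. Thus the probability that \eqref{f:nice1} and \eqref{f:nice2} hold and $\Pr(y\mid Q,x,t')>n^{-\gamma/2}$ is at most
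$$
\frac{n\,(D(P)+1)\,(CH)^j\,n^{\gamma/2}\,n^{-3\gamma/4}}{n(n-1)Z_j}\le n^{-\gamma/4+o(1)}\,.
$$
Hence Lemma \ref{l:stable} applies with $\xi=t'$, and its conclusion contradicts \eqref{f:large}.
\end{proof}

We need one more lemma, which is independent of the previous ones. That large families of rich projective maps concentrate on cosets of abelian groups goes back to Elekes and Kir\'aly \cite{EK}.

\begin{lemma}\label{l:motions}
There is an absolute constant $\delta>0$ such that the following situation is impossible for large $n$. A set $P\subset\X$ has $n$ points, and $x\in P$. For some points $y\in P$ we are given a set $Y_y\ni y$ of seven points on a circle with centre $x$. There is a set $G$ of at least $n^{1-\delta}$ motions such that the points $gx$, $g\in G$, are distinct and belong to $P$, and each $g\in G$ satisfies $gY_y\subseteq P$ for at least $n^{1-\delta}$ points $y$.
\end{lemma}
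\begin{proof}
Clearly, $|G|\le n$. By the Cauchy--Schwarz inequality, for $\gg n^{-2\delta}|G|^2$ pairs $g,g'\in G$ the motion $g'g^{-1}$ maps $\gg n^{1-2\delta}$ points of $P$ into $P$. By (A) there are $O(n^{1+10\delta})$ such motions. So (B) applies with $M=n^{O(\delta)}$. A non--trivial nilpotent group of motions centralizes a non--trivial motion, and hence has a subgroup of index at most two inside a one--parameter group. Thus there are a motion $g_0$, a one--parameter group $\{R_\alpha\}$ and a set $A$ of $n^{1-O(\delta)}$ parameters with $g_0R_\alpha\in G$ for $\alpha\in A$. For a group of rotations we take the parameters in $[0,2\pi)$. The point $x$ is not fixed by this group.

Choose a vector $a\ne0$ such that $\frac{d}{d\alpha}(u\cdot R_\alpha p)=\det(u,a,R_\alpha p)$ for all $u,p$. The orbits in $\X$ are the sets $\{p:p\cdot a=b\}$. At most two of them are single points, and each of them meets a circle with centre $x$ in at most two points. Along an orbit the function $F(\alpha)=x\cdot R_\alpha p$ satisfies $(F')^2=\Phi_b(F)$, where
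$$
\Phi_b(t)=(a\cdot a)(1-t^2)+2(x\cdot a)bt-(x\cdot a)^2-b^2
$$
is the Gram determinant of $x,a,R_\alpha p$. For a given $b$ there is at most one $b'\ne b$ such that $\Phi_{b'}$ is proportional to $\Phi_b$. Indeed, if $a\cdot a\ne0$, then $b'=-b$. If $a\cdot a=0$, then $x\cdot a$, $b$, $b'$ are non--zero and $bb'=(x\cdot a)^2$.

Put $P_0=g_0^{-1}P$. There are $\gg n^{1-\delta}$ points $y$, not fixed by the group, such that $R_\alpha Y_y\subseteq P_0$ for $\gg n^{-\delta}|A|$ parameters $\alpha\in A$. For each of them we can choose $y'\in Y_y$, not fixed by the group, so that the polynomials of the orbits of $y$ and $y'$ are not proportional: at most six points of $Y_y$ are excluded. Both orbits contain $n^{1-O(\delta)}$ points of $P_0$, and there are only $n^{O(\delta)}$ such orbits. So one pair of orbits serves $n^{1-O(\delta)}$ points $y$.

Parametrize these two orbits by the group. The pairs $(y,y')$ become distinct points of the plane curve $F_1(\alpha_1)=F_2(\alpha_2)$. Its slope is $\pm(\Phi_b(t)/\Phi_{b'}(t))^{1/2}$, where $t=F_1(\alpha_1)$. The ratio under the root is a non--constant rational function of degree at most two. Hence the curve is a union of $O(1)$ points and graphs of strictly convex or concave functions. One of these graphs contains $n^{1-O(\delta)}$ of our pairs. Its translates by $A\times A$ have $n^{3-O(\delta)}$ incidences with the $O(n^2)$ points which represent $P_0\times P_0$ (for rotations we take all representatives in $[0,4\pi)^2$). By (C) the number of incidences is $O(n^{8/3})$. This is a contradiction if $\delta$ is small.
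\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dich}]
Let $r\ge6$ be a large absolute constant, to be chosen below. Put $\gamma=\delta/(2r)$, with $\delta$ from Lemma \ref{l:motions}. By Lemma \ref{l:bases} we may assume that the probability in that lemma is at least some fixed $\theta>0$. For a good pair $(x,y)$ of length $t$ put
$$
S(x,y)=\{y'\in Y^+(x,t):y\cdot y'\in L_t\}\,.
$$
At least half of the pairs of any typical length are good. So the sum of $|S(x,y)|/|Y^+(x,t)|$ over all good pairs is at least $\theta n(n-1)/2$. The pairs with $|Y^+|<\theta|Y|/8$ contribute at most $\theta n(n-1)/8$, and so do those with $|S|<\theta|Y^+|/8$. Hence $\gg\theta n^2$ good pairs satisfy $|S(x,y)|\ge\theta^2|Y(x,t)|/64$.

In each distance class $Y$ choose a subset $S$ with $|S|\ge\theta^2|Y|/64$ for which $\|\E_S\beta\|$ is maximal. Apply \eqref{f:A2} to the partition into the sets $S$ and $Y\setminus S$. It shows that this maximum has expectation $o(H)$. Together with \eqref{f:A3} it follows that, apart from $o(n^2)$ of our pairs, the set $S=S(x,y)$ satisfies
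$$
|S|\to\infty\,,\qquad\|\E_S\beta\|=o(H)\,,\qquad \E_S\big\|(|\beta|-\La(t)/2)_+\big\|=o(H)\,.
$$
Take $r$ independent random points of $S$. Truncating $\beta_v$ at $\pm\La_v/2$ and using the variance bound at each place, we see that the mean of $\beta$ over these points has expected norm $O(H/\sqrt r)$. So we can fix distinct points $y_1,\dots,y_r\in S(x,y)\setminus\{y\}$ with
\begin{equation}\label{f:balanced}
\Big\|\frac1r\sum_{i\le r}\beta(x,y_i)\Big\|\ll\frac{H}{\sqrt r}\,.
\end{equation}
Keeping at least a third of the pairs, we may assume that all of them are good with the same reference points $q,q'$. We normalize $\zeta_x(q)=1$ for all $x$. The {\it shape} of a remaining pair $(x,y)$ is the tuple
$$
(t,u_1,\dots,u_r)\,,\qquad u_i=\zeta_x(z_{y_i})/\zeta_x(z_y)\,.
$$
The number $u_i$ describes the rotation about $x$ taking $y$ to $y_i$. So it has at most two values once $t$ and $y\cdot y_i\in L_t$ are known. Hence there are at most $D(P)(2n^\gamma)^r\le n^{1+\delta/2+o(1)}$ shapes.

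Let $(x,y)$ and $(\tilde x,\tilde y)$ have the same shape, and let $g$ be the motion taking the first pair to the second. Then $\zeta_{\tilde x}\circ g=\tau\zeta_x$, where $\tau=\zeta_{\tilde x}(z_{\tilde y})/\zeta_x(z_y)$. Thus $g$ is determined by $x,\tilde x,\tau$, and $gy_i=\tilde y_i$ for all $i$. Since $\beta_v(x,y_i)=\beta_v(x,y)+\log|u_i|_v$, estimate \eqref{f:balanced} gives
\begin{equation}\label{f:tau}
\big\|\log|\tau|-\rho(\tilde x)+\rho(x)\big\|=\|\beta(\tilde x,\tilde y)-\beta(x,y)\|\ll H/\sqrt r\,.
\end{equation}

We use twice the following observation. Suppose that $0\le f_1,\dots,f_l\le F$, $\|F\|\le CH$, $\|f_i\|\ge cH$ and $l\ge2C/c$. Then $\|\min(f_i,f_{i'})\|\ge c^2H/(2C)$ for some $i\ne i'$. This is the Cauchy--Schwarz inequality for subsets of measure $cH$ of the regions under the graphs.

First apply it to the functions $\pi(x,y)\le b(t)$ for the pairs of one shape. Call two such pairs, possibly equal, {\it linked} if $\|\min(\pi(x,y),\pi(\tilde x,\tilde y))\|\ge c_1H$. If $c_1>0$ is a small absolute constant, then a family of pairs of one shape, no two of which are linked, has size $O(1)$. By Tur\'an's theorem and the Cauchy--Schwarz inequality there are at least $n^{3-\delta/2-o(1)}$ linked quadruples $(x,y,\tilde x,\tilde y)$.

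Now fix $x$ and $\tilde x$. We claim that the linked quadruples with these two points give only $O(1)$ different motions. All functions $\min(\pi(x,y),\pi(\tilde x,\tilde y))$ are bounded by $S_v(z_x,w_x\,|\,q,q')$, which has norm $O(H)$. So there is an absolute constant $l$ with the following property. Among any $l$ of these quadruples there are two, with parameters $\tau_1,\tau_2$, such that the minimum $\pi^*$ of their four functions $\pi$ has norm $\gg H$. By \eqref{f:S},
$$
\pi_v(x,y)\le S_v(z_x,w_x\,|\,z_y,q)=\log^+\frac1{|\zeta_x(z_y)-1|_v}+O(\iota_v)\,.
$$
The ratio $\tau_1/\tau_2$ is a product of four numbers of the form $\zeta_x(z_y)^{\pm1}$, one for each of the four pairs. So if $\tau_1\ne\tau_2$, then
$$
\log^+\frac1{|\tau_1/\tau_2-1|_v}\ge\pi^*_v-O(\iota_v)\,,
$$
and hence $h(\tau_1/\tau_2)\ge\|\pi^*\|-O(1)\gg H$. But \eqref{f:tau} gives $h(\tau_1/\tau_2)\ll H/\sqrt r$. Both implied constants are absolute, and we choose $r$ so large that these bounds are incompatible. Then $\tau_1=\tau_2$, which proves the claim.

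Finally, choose a point $x$ which is the first point of at least $n^{2-\delta/2-o(1)}$ linked quadruples. They give $O(n)$ motions, and each motion comes from at most $n$ of them. So at least $n^{1-\delta/2-o(1)}$ motions come from at least $n^{1-\delta/2-o(1)}$ quadruples each. By the claim, we can keep a positive proportion of these motions so that the points $gx$ are distinct. With $Y_y=\{y,y_1,\dots,y_6\}$ we are in the situation excluded by Lemma \ref{l:motions}. Thus \eqref{f:assume} is impossible. This proves Theorem \ref{t:dich}, and Theorem \ref{t:main} follows because $D(P)\ge D_*(P)$.
\end{proof}

\section{On closed surfaces of constant curvature}

Meng \cite{Meng} proved that $n$ points on a fixed closed hyperbolic surface determine $\gg n/\log n$ distances. Theorem \ref{t:main} removes the logarithm, and it shows that the order of magnitude distinguishes flat surfaces from curved ones.

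\begin{corollary}
Let $\Sigma$ be a closed connected surface of constant curvature, and let $D_\Sigma(n)$ be the minimum of $D(P)$ over its $n$--element subsets, $n\ge2$. If the curvature is non--zero, then $n\ll_\Sigma D_\Sigma(n)\le n/2$. If it is zero, then $D_\Sigma(n)=o(n)$.
\end{corollary}
\begin{proof}
After scaling, $\Sigma$ is covered by finitely many small balls, each isometric to a ball in $\mathbb S^2$, in $\mathbb H^2$ or in the Euclidean plane. One of them contains $\gg_\Sigma n$ points of $P$, and in the curved case Theorem \ref{t:main} applies to these points. The upper bounds come from a small regular polygon and, in the flat case, from a small square grid.
\end{proof}

\begin{remark}
Our argument is by contradiction and gives no explicit value of $c$. The assumption on $D(P)$ in \eqref{f:assume} was used only in Lemma \ref{l:bases} and in the count of shapes. We do not know whether the pinned bound $D_*(P)\gg n$ holds in $\mathbb S^2$ and $\mathbb H^2$ without it.
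\end{remark}

\end{document}
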